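\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title{The structure of expansive homeomorphisms of three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed connected $3$-manifold and let $f$ be an expansive homeomorphism of $M$. We show that if $M$ is orientable, then the $3$-torus is a connected summand of $M$. In particular, the $3$-sphere admits no expansive homeomorphism. Moreover, if the recurrent points of $f$ are dense, then $f$ is topologically conjugate to a hyperbolic automorphism of the $3$-torus. Neither differentiability nor the existence of periodic points is assumed.
\end{abstract}

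\maketitle

\section{Introduction}

A homeomorphism $f$ of a compact metric space $(X,d)$ is called {\it expansive} if, for some $c>0$, any two distinct points have iterates $f^nx$, $f^ny$, $n\in\mathbb Z$, at distance greater than $c$. The basic problems are to decide which spaces carry such maps and to describe the maps under recurrence assumptions. Ma\~n\'e proved that $X$ has finite dimension, and dimension zero when $f$ is minimal (see \cite{Mane}). Shi, Xu and Yu reached the latter conclusion assuming only that every point is recurrent (see \cite{SXY}). So on a manifold there are always non-recurrent points. The natural hypothesis there is that the recurrent points are dense or, equivalently, that no point is wandering.
\medskip

O'Brien and Reddy constructed expansive homeomorphisms on all closed orientable surfaces of positive genus (see \cite{OR}). Both problems were then solved for surfaces by Hiraide and Lewowicz.

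\begin{thm}[\cite{Hi, Le}]\label{surf}
Every expansive homeomorphism of a closed orientable surface is conjugate to an Anosov or a pseudo-Anosov map. In particular, $\mathbb S^2$ carries none.
\end{thm}

Williams asked what the situation is for $3$-manifolds (see \cite{Pe}). The existing answers assume some hyperbolicity or smoothness. Vieitez showed that $f$ is conjugate to a hyperbolic automorphism of $\mathbb T^3$ if its topologically hyperbolic periodic points are dense, or if it is a $C^{1+\theta}$ diffeomorphism without wandering points (see \cite{V1, V2}, and \cite{ABP} for higher dimensions). Fisher and Rodriguez Hertz, using Plykin's work on codimension one attractors, showed that an orientable $3$-manifold with a quasi-Anosov diffeomorphism is a connected sum of tori and handles (see \cite{FRH, Pl}). For general expansive homeomorphisms, even existence on $\mathbb S^3$ has remained open (see \cite{Art}).
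\medskip

Our aim is a three-dimensional counterpart of Theorem \ref{surf} with no such assumption. The main result reads as follows.

\begin{thm}\label{main}
Let $f$ be an expansive homeomorphism of a closed connected $3$-manifold $M$.
\begin{itemize}
\item[(1)] If $M$ is orientable, then $M$ is homeomorphic to $\mathbb T^3\# M'$ for some closed $3$-manifold $M'$.
\item[(2)] If $f$ has no wandering points, then $f$ is topologically conjugate to a hyperbolic automorphism of $\mathbb T^3$.
\end{itemize}
\end{thm}

Let us comment on the statement. Franks and Robinson constructed an expansive diffeomorphism of $\mathbb T^3\#\mathbb T^3$ (see \cite{FR}). Hence neither the summand $M'$ in (1) nor the hypothesis in (2) can be dropped. We do not determine which $M'$ occur. In contrast with surfaces, local stable sets in dimension three need not be locally connected (see \cite{Art}), so they do not form a singular foliation in general.
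\medskip

The first corollary is a direct consequence of (1).

\begin{cor}
The torus $\mathbb T^3$ is the only prime closed orientable $3$-manifold with an expansive homeomorphism. In particular, $\mathbb S^3$ carries none.
\end{cor}

The second answers, in dimension three, a question stated in \cite{Po}.

\begin{cor}\label{per}
Every expansive homeomorphism of a closed $3$-manifold has a periodic point.
\end{cor}

In Section 3 we bound the dimension of the phase space by the sum of the stable and unstable dimensions. This gives a local unstable set, for $f$ or for $f^{-1}$, which locally separates $M$. In Section 4 we show that every side of such a set contains a stable continuum of definite size. In Section 5 this produces an invariant lamination by surfaces. In Section 6 we collapse its gaps and obtain a closed $3$-manifold foliated by planes. For surfaces, the results of Section 4 go back to \cite{Hi, Le}. Separating stable sets of periodic points are ordered in \cite{V1, ABP}, and our last step is modelled on Plykin's treatment of hyperbolic attractors \cite{Pl}.

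\section{Preliminaries}

This section fixes notation and lists the known results that we use.

\subsection{Hyperbolic metrics and local stable sets}

Let $f$ be an expansive homeomorphism of a compact metrizable space $X$. The next theorem is due to Fathi.

\begin{thm}[{\cite[\S5]{Fa}}]\label{fathi}
There are a compatible metric $d$ and constants $\varepsilon_0>0$ and $0<\lambda<1$ such that, for all $x,y\in X$,
\[\max\{d(fx,fy),d(f^{-1}x,f^{-1}y)\}\geq\min\{\lambda^{-1}d(x,y),\varepsilon_0\}.\]
If $\dim X>0$, then $f$ has positive topological entropy.
\end{thm}

We always use this metric, and $B(x,r)$ denotes an open ball. Fix $0<c<\varepsilon_0/4$. A set is {\it small} if its diameter is less than $c$. If $d_i=d(f^ix,f^iy)\leq4c$ for $a\leq i\leq b$, then $d_i\leq\lambda\max\{d_{i-1},d_{i+1}\}$ for $a<i<b$, and hence
\begin{equation}\label{hyp}
d_i\leq\max\{\lambda^{i-a}d_a,\ \lambda^{b-i}d_b\}\qquad(a\leq i\leq b).
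\end{equation}
The {\it local stable set} of $x$ is
\[W^s(x)=\{y: d(f^nx,f^ny)\leq c\text{ for all }n\geq0\}.\]
The {\it local unstable set} $W^u(x)$ is defined in the same way with $f^{-1}$. By \eqref{hyp} we have the following properties, and their analogues for $f^{-1}$.
\begin{itemize}
\item[(P1)] The relation $y\in W^s(x)$ is closed. So a compact set missing $W^s(x)$ misses $W^s(x')$ for all $x'$ near $x$.
\item[(P2)] If $y\in W^s(x)$, then $d(f^nx,f^ny)\leq\lambda^nd(x,y)$ for $n\geq0$.
\item[(P3)] On a small set, $y\in W^s(x)$ is an equivalence relation.
\item[(P4)] The set $W^s(x)\cap W^u(y)$ has at most one point. We denote it by $[x,y]$ when it exists. This {\it bracket} has a closed domain and is continuous, and $[x,x]=x$.
\end{itemize}

On a closed connected manifold of positive dimension, every point lies in a stable and in an unstable continuum of uniform size (see \cite[Lemma 2.1]{Le}, \cite{Hi}, and \cite{Po} for the validity in all dimensions). In that case we decrease $c$ so that the following holds for both $f$ and $f^{-1}$.
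\begin{itemize}
\item[(P5)] Every $x$ is joined by a continuum in $W^s(x)$ to a point at distance $c$ from $x$.
\end{itemize}
By (P4), local stable and unstable sets are then nowhere dense.

\begin{lem}\label{finite}
If $A\subset X$ is covered by $m$ local unstable sets and $f^k(A)\subset A$ for some $k\geq1$, then $A$ has at most $m$ points.
\end{lem}

\begin{proof}
Given $m+1$ distinct points of $A$, two of them have their $f^{nk}$-images in one local unstable set. These two are within $2c\lambda^{nk}$ of each other, which is impossible for large $n$.
\end{proof}

\subsection{Topological dimension}

We need three classical facts. See \cite{En} for the first two, due to Ostrand and Hurewicz, and \cite{FP, Al} for the third.

\begin{thm}\label{dimfacts}
Let $A$ and $A'$ be compact metric spaces.
\begin{itemize}
\item[(i)] If $\dim A\leq u$, then $A$ has finite closed covers of arbitrarily small mesh which split into $u+1$ families of pairwise disjoint sets.
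\item[(ii)] If all fibres of a continuous map $A\to A'$ have dimension at most $s$, then $\dim A\leq\dim A'+s$.
\item[(iii)] If $A\subset\mathbb R^3$ and $\dim A=2$, then $A$ separates some connected open subset of $\mathbb R^3$.
\end{itemize}
\end{thm}

\subsection{Cell-like maps and foliations}

Manifolds have no boundary. A nonempty compact subset of a manifold is {\it cell-like} if it is null-homotopic in each of its neighborhoods. A {\it cell-like map} is a proper continuous surjection with cell-like fibres. A {\it generalized $n$-manifold} is a Euclidean neighborhood retract with the local homology groups of $\mathbb R^n$.

\begin{thm}\label{ce}
\begin{itemize}
\item[(i)] A finite-dimensional metric space which is the image of an $n$-manifold under a cell-like map is a generalized $n$-manifold. Every generalized $2$-manifold is a surface \cite{Da, Wi}.
\item[(ii)] If there is a cell-like map between two $3$-manifolds, and each fibre lies in an open $3$-cell, then the manifolds are homeomorphic \cite{Arm, Si}.
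\end{itemize}
\end{thm}

The next theorem is due to Rosenberg for $C^2$ foliations \cite{Ro}. For $C^0$ foliations see \cite{Ga, Li}; their leaves can always be smoothed by \cite{Ca}.

\begin{thm}\label{planes}
A closed connected orientable $3$-manifold with a $C^0$ foliation by planes is homeomorphic to $\mathbb T^3$.
\end{thm}

We also use two consequences of Ker\'ekj\'art\'o's theorem (see \cite{CK}). Every involution of the plane has a fixed point, and an orientation-reversing involution of a surface has no isolated fixed point.

\subsection{Canonical coordinates}

If $[x,y]$ exists for all sufficiently close $x$ and $y$, then $f$ has the pseudo orbit tracing property (see \cite{Om}). Together with the main theorem of \cite{Hi2}, this gives the following.

\begin{thm}\label{torus}
Let $f$ be an expansive homeomorphism of $\mathbb T^n$ for which $[x,y]$ exists whenever $d(x,y)$ is sufficiently small. Then $f$ is conjugate to a hyperbolic automorphism.
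\end{thm}

\section{A dimension inequality}

A key lemma of \cite{Mane}, also used in \cite{SXY}, provides a nontrivial stable or unstable continuum as soon as $\dim X>0$. We need a version for higher dimensions.

\begin{thm}\label{dim}
Let $f$ be an expansive homeomorphism of a compact metric space $X$. If $\dim W^s(x)\leq s$ and $\dim W^u(x)\leq u$ for all $x$, then $\dim X\leq s+u$.
\end{thm}

\begin{proof}
Call a subset of a metric space {\it $(R,r)$-decomposable} if it is covered by $u+1$ families, each consisting of sets of diameter at most $R$ at mutual distances at least $r$. We borrow the union argument of asymptotic dimension theory \cite{BD}.

\medskip
\noindent{\bf Claim 1.} If $A$ is $(R,r)$-decomposable, $A'$ is $(R',r')$-decomposable and $r'\leq R'\leq r/5$, then $A\cup A'$ is $(R+r,r')$-decomposable.

A member of the $j$-th family for $A'$ is at distance less than $r'$ from at most one member of the $j$-th family for $A$. If there is one, merge it into that member. The enlarged sets and the unmerged sets form the required $j$-th family.

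\medskip
Put $W^u_n(x)=\{y:d(f^{-i}x,f^{-i}y)\leq c\text{ for }0\leq i\leq n\}$.

\medskip
\noindent{\bf Claim 2.} For each $R>0$ there is $r(R)\in(0,R]$ such that, for all large $n$, all the sets $W^u_n(x)$ are $(R,r(R))$-decomposable.

By Theorem \ref{dimfacts}(i), some neighborhood of $W^u(x)$ is $(R,r_x)$-decomposable with $r_x>0$. It contains $W_n^u(y)$ for all large $n$ and all $y$ near $x$. The claim follows by compactness of $X$.

\medskip
Let $B$ be a small compact set. It suffices to prove $\dim B\leq s+u$. Call $x,y\in B$ {\it $n$-close} if $d(f^ix,f^iy)\leq c$ for $0\leq i\leq n$. Put $\rho_n(x,y)=d(f^nx,f^ny)$ in that case, and $\rho_n(x,y)=c$ otherwise. If $\rho_n(x,y)+\rho_n(y,z)<c$, then $x$ and $z$ are $n$-close by \eqref{hyp}. Thus $\rho_n$ is a compatible metric on $B$.

Cover $X$ by small sets $A_1,\dots,A_m$. By \eqref{hyp}, being $n$-close is an equivalence relation on $B\cap f^{-n}A_j$. Distinct classes are at $\rho_n$-distance $c$, and $f^n$ embeds the class of $x$ isometrically in $W_n^u(f^nx)$. So, for each $R\leq c$ and all large $n$, the set $B\cap f^{-n}A_j$ is $(R,r(R))$-decomposable for $\rho_n$. Use this with $R=R_j$, where $R_1=c/5$ and $R_{j+1}=r(R_j)/5$, and apply Claim 1 repeatedly. We find that $(B,\rho_n)$ is $(c/2,r)$-decomposable for all large $n$, with $r=r(R_m)$ independent of $n$. We may take the families to be finite and their members closed.

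Let $B'$ be the quotient of $B$ by the closed equivalence relation $y\in W^s(x)$. It is compact and metrizable. Equivalent points are at $\rho_n$-distance at most $\lambda^nc$. So for large $n$ the members of one family have disjoint images in $B'$, and we get a finite closed cover of $B'$ of multiplicity at most $u+1$. Its mesh tends to $0$ as $n\to\infty$, since a limit of $n$-close pairs is an equivalent pair. Thus $\dim B'\leq u$, and Theorem \ref{dimfacts}(ii) gives $\dim B\leq s+u$.
\end{proof}

\section{Some lemmas on the sides of unstable sets}

From now on, $f$ is an expansive homeomorphism of a closed connected $3$-manifold $M$. Let $O$ be a small open set and $x\in O$. A {\it side of $x$ in $O$} is a component of $O\setminus W^u(x)$ whose closure contains $x$. Let $v(x,O)$ be the number of sides, and put $v_r(x)=v(x,B(x,r))$.

\begin{lem}\label{prong}
If $U$ is a side of $x$ in $O$, then some continuum in $W^s(x)\cap\overline U$ joins $x$ to $\partial O$.
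\end{lem}

\begin{proof}
Suppose not. We shall push part of $U$ onto $W^u(x)$ along stable sets, and so construct a non-surjective map homotopic to the identity.

The compact set $W^s(x)\cap\overline U$ is a disjoint union of closed sets $C$ and $C'$ with $x\in C\subset O$ (see \cite[Chapter V]{Na}). Choose an open set $N\supset C$ with $\overline N\subset O\setminus C'$. Let $A$ be the compact set of all $z\in\overline U\cap\overline N$ for which $\pi(z)=[z,x]$ exists. Then $\pi$ is continuous on $A$, and $\pi^{-1}(x)=C$. Since $\partial U\cap O\subset W^u(x)$, the map $\pi$ is the identity on $A\setminus U$.

By (P1) and (P3), there is an open set $N'$ with $C\subset N'\subset N$ such that $W^s(z)$ misses $\overline U\cap\partial N$ for $z\in N'$. For $z\in N'\cap U$, the continuum given by (P5) meets $\partial(U\cap N)$. It must do so in $\partial U\cap\overline N\subset W^u(x)$. Hence $N'\cap U\subset A$. Take $\rho>0$ with $\pi^{-1}(B(x,\rho))\subset N'$. Then
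\[A_0=\{z\in A\cap U:d(\pi z,x)<\rho\}\]
is open in $M$ and contains all points of $U$ near $x$.

Fix a Riemannian metric on $M$. Take $n$ so large that $\lambda^nc<\rho$, and that points at $d$-distance at most $\lambda^nc$ are joined by a unique shortest geodesic, of $d$-diameter less than $c/4$. For $z\in A$ put
\[\psi(z)=\max_{0\leq i\leq n}d(f^i\pi z,f^ix).\]
If $\psi(z)\leq c$, then $f^n\pi z\in W^u(f^nx)$, so $\psi(z)=d(f^n\pi z,f^nx)$ and $d(\pi z,x)<\rho$. Let $\theta:A\to[0,1]$ be continuous, equal to $1$ where $\psi\leq c/2$ and to $0$ where $\psi\geq c$. For $z\in A$, let $g(f^nz)$ be the point with parameter $\theta(z)$ on the geodesic from $f^nz$ to $f^n\pi z$. Let $g$ be the identity off $f^nA$.

The map $g$ is continuous on the compact set $f^nA$, and is the identity outside the open set $f^nA_0\subset f^nA$. So it is continuous. Replacing $\theta$ by $t\theta$ shows that it is homotopic to the identity. Its mod $2$ degree is therefore $1$, and it is onto.

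Choose $a\in A_0$ so near $x$ that $\psi(a)<c/2$ and $d(f^na,f^nx)<c/4$, and let $g(f^nz)=f^na$. If $z\notin A$ or $\psi(z)\geq c$, then $z=a$, which is absurd. If $\psi(z)\leq c/2$, then $a=\pi z\in W^u(x)$, although $a\in U$. In the remaining case $d(f^na,f^nx)\geq\psi(z)-c/4>c/4$, again a contradiction.
\end{proof}

We now set up notation near a point $x\in M$. Let $O=B(x,r)$ with $r<c/2$, and let $S=\{z:d(x,z)=r/2\}$. For $y\in B(x,r/2)$, let $C_y$ be the component of $y$ in
\[\{z\in W^s(y):d(x,z)\leq r/2\}.\]
It meets $S$, by (P5) and the Boundary Bumping Lemma \cite[Chapter V]{Na}. Two sets $C_y$ which meet are equal, and $y_n\to y$ implies $\limsup C_{y_n}\subset C_y$. Since $C_y$ is connected, the following holds for $z\in O$.
\begin{itemize}
\item[$(*)$] If $C_y$ meets a component $U$ of $O\setminus W^u(z)$ and is not contained in it, then $[y,z]$ exists and lies in $C_y\cap\overline U$.
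\end{itemize}
In particular, $C_y\setminus\{y\}$ is covered by the sides of $y$ in $O$. Conversely, for each side $U$ of $y$, Lemma \ref{prong} and boundary bumping give a continuum in $C_y\cap(U\cup\{y\})$ from $y$ to $S$.

As $C_x\cap S$ is compact, $x$ has finitely many sides $U_1,\dots,U_m$. Choose continua $K_i\subset U_i$ whose interiors cover $C_x\cap S$. Then choose a connected open neighborhood $V\subset B(x,r/2)$ of $x$ such that, for $y\in V$,
\[W^u(y)\cap\bigcup_iK_i=\emptyset\qquad\text{and}\qquad C_y\cap S\subset\bigcup_iK_i.\]
Let $U_i(y)$ be the component of $O\setminus W^u(y)$ containing $K_i$. These components need not be distinct.

\begin{lem}\label{sides}
Let $y\in V$.
\begin{itemize}
\item[(a)] The sides of $y$ in $O$ are the sets $U_i(y)$ with $C_y\cap K_i\neq\emptyset$. In particular, $v(y,O)\leq v(x,O)$.
\item[(b)] $V\setminus W^u(y)\subset\bigcup_iU_i(y)$.
\item[(c)] If $y\notin W^u(x)$, then $x\in U_i(y)$ for all $i$ with at most one exception.
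\end{itemize}
\end{lem}

\begin{proof}
Part (a) follows from the preceding discussion. A component of $O\setminus W^u(y)$ which meets $V$ has a boundary point $y'\in V\cap W^u(y)$. It is a side of $y'$, and $U_i(y')=U_i(y)$, so (b) follows from (a). For (c), join $x$ to each $K_i$ by a continuum in $C_x\cap(U_i\cup\{x\})$. The set $W^u(y)$ misses $x$ and has at most one point in $C_x$. So it meets at most one of these continua.
\end{proof}

By (b), applied to a sufficiently small ball, the sides of $x$ in any small open set cover, together with $W^u(x)$, a neighborhood of $x$. It follows that $v(x,O)\leq v(x,O')$ whenever $x\in O'\subset O$. Put $v(x)=\lim_{r\to0}v_r(x)$. Since $f$ maps the germ of $W^u(x)$ at $x$ onto that of $W^u(fx)$, we have $v(fx)=v(x)$.

Fix $r_0\leq c/3$ such that each ball $B(x,r_0)$ lies in an open $3$-cell $Q_x\subset B(x,c/3)$.

\begin{lem}\label{mv}
Let $\lambda^nc<r\leq r_0$ and $x'=f^{-n}x$. Then $v_r(x')\leq v_{r_0}(x)$. If equality holds and $y\in B(x,r_0)$ lies in the closures of two sides of $x$ in $B(x,r_0)$, then $v(f^{-n}y,B(x',r))\geq2$.
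\end{lem}

\begin{proof}
Let $\sigma$ be a function on $B(x',r)\setminus W^u(x')$ which labels the components by distinct integers. Put $P=W^u(x)$ and
\[G=\{w\in Q_x: f^{-n}w\in B(x',r),\ d(f^{-i}w,f^{-i}x)<c\text{ for }0\leq i\leq n\}.\]
This open set contains $Q_x\cap P$, and $\sigma\circ f^{-n}$ is defined and locally constant on $G\setminus P$. Since $H^1(Q_x)=0$, the Mayer--Vietoris sequence for $Q_x=G\cup(Q_x\setminus P)$ gives
\[\sigma\circ f^{-n}=\sigma'+\sigma''\quad\text{on }G\setminus P,\]
with $\sigma'$ locally constant on $Q_x\setminus P$ and $\sigma''$ locally constant on $G$. Thus $\sigma'$ takes at least $v_r(x')$ values in every neighborhood of $x$. It is constant on each side of $x$ in $B(x,r_0)$, so $v_r(x')\leq v_{r_0}(x)$.

If equality holds, $\sigma'$ takes different values on different sides. Then $\sigma'$ is non-constant in every neighborhood of $y$, and so is $\sigma$ in every neighborhood of $f^{-n}y$.
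\end{proof}

\begin{lem}\label{sing}
The set $\Sigma=\{x:v(x)\geq3\}$ is finite, and $v_{r_0}=v$ on $\Sigma$.
\end{lem}

\begin{proof}
Let $A=\{y:v_{r_0}(y)\geq3\}$. Given $x\in M$, take $O=B(x,r_0/2)$ and $V$ as above. Any $y\in A\cap V$ has $v(y,O)\geq3$, so it lies in $W^u(x)$ by Lemma \ref{sides}(a),(c). Thus finitely many local unstable sets cover $A$. By Lemma \ref{mv}, $f^nA\subset A$ for all large $n$. Hence $A$ is finite by Lemma \ref{finite}, and it is invariant.

By Lemma \ref{mv}, each point of $\Sigma$ has an iterate in $A$, so $\Sigma=A$. The same lemma, with $n$ a large multiple of the period, gives the last assertion.
\end{proof}

Define
\[\Lambda_0=\{x\in M:v_{r_0}(f^nx)\geq2\text{ for all }n\in\mathbb Z\}.\]
By Lemma \ref{sing}, $v(x,O)=v(x)$ whenever $x\in\Lambda_0$ and $x\in O\subset B(x,r_0)$.

\begin{lem}\label{sat}
The set $\Lambda_0$ is compact and invariant, and contains the $\omega$-limit set of every $x$ with $v(x)\geq2$. If $x\in\Lambda_0$ and $x\in O\subset B(x,r_0)$, then each point of $O$ lying in the closures of two sides of $x$ in $O$ belongs to $\Lambda_0$.
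\end{lem}

\begin{proof}
By Lemma \ref{mv}, a point $y$ belongs to $\Lambda_0$ as soon as $v_{r_0/2}(f^{-n}y)\geq2$ for all large $n$. By Lemma \ref{sides}(a), a limit of points with $v_{r_0}\geq2$ has $v_{r_0/2}\geq2$. If $v(x)\geq2$, then $v_{r_0}(f^nx)\geq2$ for all large $n$. These facts prove the first sentence.

Let $y$ be a point as in the second sentence. Distinct sides of $x$ in $O$ lie in distinct sides in $B(x,r_0)$, and $v_{r_0}(f^{-n}x)=v(x)=v_{r_0}(x)$. So, for large $n$, Lemma \ref{mv} gives
\[v_{r_0/2}(f^{-n}y)\geq v(f^{-n}y,B(f^{-n}x,r_0))\geq2.\qedhere\]
\end{proof}

Let $\Lambda$ be the set of points of $\Lambda_0$ having no neighborhood in $\Lambda_0$ which is covered by countably many local unstable sets. It is compact. It is also invariant, because the image of a local unstable set under $f^{\pm1}$ is covered by finitely many such sets.

\begin{lem}\label{nonempty}
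After replacing $f$ by $f^{-1}$ if necessary, $\Lambda\neq\emptyset$.
\end{lem}

\begin{proof}
By Theorem \ref{dim}, we may assume that some local unstable set has dimension at least $2$. Being nowhere dense, it has dimension exactly $2$. It has a compact $2$-dimensional subset lying in a small open $3$-cell. By Theorem \ref{dimfacts}(iii) and (P3), there are a small connected open set $O$ and $y\in O$ such that $O\setminus W^u(y)$ is a disjoint union of two nonempty open sets. This union is dense in $O$, so the two closures share a point of $O$. At that point $v\geq2$. Hence $\Lambda_0\neq\emptyset$.

Take $x\in\Lambda_0$, with $O=B(x,r_0)$ and $V$ as above. The sets $\overline{U_i}$ cover $V$. So the points belonging to two of them separate $V$, and they lie in $\Lambda_0$. Thus $\dim\Lambda_0>0$. By Theorem \ref{fathi} and the variational principle, $\Lambda_0$ carries a non-atomic invariant probability measure. This measure vanishes on each $W^u(z)$, since $\diam f^{-n}W^u(z)\to0$. Its support is therefore contained in $\Lambda$.
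\end{proof}

\section{An invariant lamination by surfaces}

Here we describe $\Lambda$ and its gaps locally. Fix $x\in\Lambda_0$, and keep the notation of Lemma \ref{sides} with $O=B(x,r_0/2)$. Thus $m=v(x)$. Shrink $V$ so that $V\cap\Sigma\subset\{x\}$. Put
\[E_i=\{y\in\Lambda_0\cap V:\ C_y\cap K_i\neq\emptyset,\ \ U_i(y)\neq U_j(y)\text{ for all }j\neq i\}.\]
These sets contain $x$. They are closed in $V$, since $U_i(y)=U_j(y)$ is an open condition by (P1).

They also cover $\Lambda_0\cap V$. This is clear for points of $W^u(x)$. If $y\in\Lambda_0\cap V$ is not in $W^u(x)$, then by Lemma \ref{sides} there are exactly two distinct sets $U_j(y)$. Both are sides of $y$, and $y\in E_i$ for the exceptional index $i$.

If $m=2$, then $E_1=E_2=\Lambda_0\cap V$, and we use only the index $i=1$. If $m\geq3$ and $y\in E_i\setminus W^u(x)$, then $i$ must be the exceptional index. So in that case
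\begin{equation}\label{exc}
x\in U_j(y)\quad\text{and}\quad y\notin E_j\qquad\text{for all }j\neq i.
\end{equation}

Fix $i$ and write
\[E=E_i,\quad K^+=K_i,\quad K^-=\bigcup_{j\neq i}K_j,\quad U^+(y)=U_i(y),\quad U^-(y)=\bigcup_{j\neq i}U_j(y).\]
Let $\Gamma$ be the set of $y\in V$ such that $C_y$ meets both $K^+$ and $K^-$. By Lemma \ref{sides}(a), $E\subset\Gamma$. Choose an open neighborhood $V'\subset V$ of $x$ such that every existing bracket of two points of $V'$ lies in $V$.

\begin{lem}\label{cross}
Let $t,t'\in E\cap V'$.
\begin{itemize}
\item[(a)] For $y\in\Gamma\cap V'$, the point $[y,t]$ exists and lies in $E\cap C_y$. Its complement in $C_y$ is the disjoint union of $C_y\cap U^+(t)$ and $C_y\cap U^-(t)$.
\item[(b)] The open set $G(t,t')=V'\cap U^+(t)\cap U^-(t')$ is contained in $\Gamma$.
\end{itemize}
\end{lem}

\begin{proof}
(a) By $(*)$, the point $w=[y,t]$ exists. It lies in $C_y$ and in the closures of $U_i(t)$ and of some $U_j(t)$, $j\neq i$. These are two sides of $t$ if $t\notin W^u(x)$, and two sides of $x$ otherwise. So $w\in\Lambda_0$ by Lemma \ref{sat}. As $C_w=C_y$ and $U_l(w)=U_l(t)$ for all $l$, we get $w\in E$. Finally, $C_y\setminus\{w\}$ is covered by the sides of $w$.

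(b) Let $z\in G(t,t')$. Then $C_z$ meets $K^+$ or $K^-$. In the first case, $(*)$ shows that $w=[z,t']$ lies in $C_z$, and that the component of $U^-(t')$ containing $z$ is a side of $w$. By Lemma \ref{sides}(a), $C_z=C_w$ meets $K^-$. In the second case, use $t$ in the same way.
\end{proof}

Let $D$ and $T$ be sufficiently small open neighborhoods of $x$ in $E\cap W^u(x)$ and $E\cap W^s(x)$, respectively. By Lemma \ref{cross}(a), the bracket maps $D\times T$ homeomorphically onto an open neighborhood $[D,T]$ of $x$ in $E$. The inverse map is $w\mapsto([w,x],[x,w])$. Moreover $T\subset C_x$.

For $t,t'\in T$, write $t<t'$ if $t'\in U^+(t)$. Each of the two sets $(C_x\cap U^\pm(t))\cup\{t\}$ is connected and meets $K^\pm$. If $t'\neq t$, one of them misses $t'$, and is therefore contained in the corresponding set $U^\pm(t')$. It follows that $<$ is a linear order, along which $C_x\cap U^-(t)$ increases and $C_x\cap U^+(t)$ decreases. Its open rays are open in $T$, so compact subsets of $T$ carry the order topology. We shrink $T$ to an order interval of a compact neighborhood of $x$. Then the closed intervals of $T$ are compact. Later we shrink $T$ only to order intervals.

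Let $T^*$ be the set of points all of whose neighborhoods in $T$ are uncountable. It is closed in $T$ and has no isolated points. Call the index $i$ {\it active} if $x\in T^*$, and assume this for the moment.

Choose $t<t_0<t'$ in $T$. By Lemma \ref{cross}, the map $z\mapsto[z,t_0]$ sends the open neighborhood $G(t,t')$ of $t_0$ continuously into $E\cap W^u(t_0)$, and fixes the points of this set. So $E\cap W^u(t_0)$ is locally connected near $t_0$. By the product structure, $D$ is locally connected near $x$, and we take $D$ connected. Then
\begin{equation}\label{order}
[D,t']\subset U^+(t)\quad\text{and}\quad[D,t]\subset U^-(t')\qquad\text{whenever }t<t'.
\end{equation}
Hence the monotonicity found on $C_x$ holds on every $C_y$ with $y\in D$. For $t<t'$ put
\[I(y;t,t')=C_y\setminus\big(U^-(t)\cup U^+(t')\big).\]
This is a continuum, since $C_y$ retracts onto it by collapsing the two removed parts to the {\it endpoints} $[y,t]$ and $[y,t']$. It varies upper semicontinuously with $y$.

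As $y,t,t'\to x$, the set $I(y;t,t')$ shrinks to $x$. Indeed, a point of $C_x\setminus\{x\}$ lies in some $U_j$, and so it has a neighborhood contained in $U_j(s)$ for all $s$ near $x$. We may thus assume that all the sets $I(y;t,t')$ lie in $V'$. By Lemma \ref{cross}, the set
\[H(t,t')=\{z\in G(t,t'):[z,x]\in D\}\]
is open in $M$. It is the union of the sets $I(y;t,t')$, $y\in D$, with their endpoints removed.

A point of $T^*$ is {\it two-sided} if it is a limit of $T^*$ both from above and from below. All but countably many points are two-sided. A pair $t<t'$ in $T^*$ is {\it admissible} if $t$ is a limit of $T^*$ from above and $t'$ is a limit from below. In that case we call $H(t,t')$ a {\it box}. Let $T^*(t,t')$ be the set of points of $T^*$ strictly between $t$ and $t'$. Identifying consecutive points turns it into an open arc $J$.

\begin{lem}\label{box}
For each box $H=H(t,t')$ there is a cell-like map $\varphi:H\to D\times J$ with first coordinate $z\mapsto[z,x]$. Its fibres are the points $[y,s]$ with $s$ two-sided, and the sets $I(y;s,s')$ with $s<s'$ consecutive in $T^*(t,t')$. Moreover, $D$ is a surface.
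\end{lem}

\begin{proof}
Let $z\in H$ and $y=[z,x]$. The sets $\{s:z\in U^+(s)\}$ and $\{s:z\in U^-(s)\}$ are open in $T$ by (P1). They are an initial and a final segment, and $s$ lies in neither only if $z=[y,s]$. So $z$ belongs to exactly one of the listed fibres. This defines a surjection $\varphi$. For two-sided $s$, the open sets $H\cap U^\pm(s)$ are the preimages of the two rays of $J$ at $s$. Thus $\varphi$ is continuous. It is proper because $\bigcup_{y\in D_1}I(y;s,s')$ is compact for compact $D_1\subset D$.

Let $I=I(y;s,s')$ be a fibre, and let $N$ be a connected open neighborhood of $I$. Choose an open $3$-cell $Q'\subset N$ containing both endpoints. Put
\[D_n=\{y'\in D:d(f^jy',f^jy)\leq c\text{ for }0\leq j\leq n\},\qquad Z=\bigcup_{y'\in D_n}I(y';s,s').\]
The sets $D_n$ shrink to $y$. Take $n$ so large that $\lambda^nc<r_0$, that $Z$ is a compact subset of $N$, and that $[D_n,s]\cup[D_n,s']\subset Q'$. Then the cell $Q=f^{-n}(Q_{f^ny})$ contains $I$.

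Suppose that $z\in Q\cap I(y';s,s')$ with $y'\in D_n$. Then $d(f^ny',f^ny)<\lambda^nc+c/3<c$. Since $f^ny'\in W^u(f^ny)$, all the inequalities defining $D_n$ are strict at $y'$. Hence $z$ is interior to $Z$ unless it is an endpoint. This shows that $Q\cap\partial Z\subset Q'$. By Tietze's theorem, this inclusion extends to a map $Q\setminus\operatorname{int}Z\to Q'$. Together with the inclusion of $Q\cap Z$, it gives a continuous map $Q\to N$ which is the identity on $I$. As $Q$ is contractible, $I$ is null-homotopic in $N$.

By Theorem \ref{ce}(i), $D\times J$ is a generalized $3$-manifold. Multiplying by $J$ shifts local homology by one degree. So the retract $D$ is a generalized $2$-manifold, hence a surface.
\end{proof}

From now on $D$ is an open disc. We restore the index, and call the sets $[D_i,T_i^*]$ with $i$ active the {\it charts at $x$}. There is at most one if $x\notin\Sigma$.

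\begin{lem}\label{chart}
Let $x\in\Lambda$. If the sets $D_i$ and $T_i$ are sufficiently small, then the following hold.
\begin{itemize}
\item[(a)] The union of the charts at $x$ is an open neighborhood of $x$ in $\Lambda$. Distinct charts at $x$ meet only in $x$, and each chart with $x$ removed is open in $\Lambda$.
\item[(b)] If $x\in\Sigma$ and $i$ is active, then $x$ is the least element of $T_i^*$, and the $i$-th chart agrees near $x$ with the closure of $\Lambda\cap U_i$.
\item[(c)] Each box of the $i$-th chart satisfies $H(t,t')\cap\Lambda=[D_i,T_i^*(t,t')]$.
\end{itemize}
\end{lem}

\begin{proof}
By (P4), a nonempty product $[D',T']$ is covered by countably many local unstable sets exactly when $T'$ is countable. The sets $E_i$ form a finite closed cover of $\Lambda_0\cap V$. So in some neighborhood $V''$ of $x$, the set $\Lambda$ is the union of the charts, and each chart is relatively closed there.

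Suppose that $x\in\Sigma$. By \eqref{exc}, $x$ is the least element of $T_i$. By \eqref{order}, $[D_i,T_i^*\setminus\{x\}]\subset U_i$ for active $i$, and (b) follows.

Each $y\in D_i\setminus\{x\}$ has exactly two sides, namely $U_i$ and some $U_l$. The index $l=l(i)$ does not depend on $y$, since $D_i\setminus\{x\}$ is connected. Suppose that $D_i\cap D_j\neq\{x\}$ for two active indices. Then $l(i)=j$ and $l(j)=i$. Near $x$, a point of $\overline{U_i}$ lying in the closure of another side belongs to $D_i$, by Lemmas \ref{sat} and \ref{sides}(a). The same holds for $j$. So the closed sets
\[\overline{U_i}\cup\overline{U_j}\qquad\text{and}\qquad\bigcup_{l\neq i,j}\overline{U_l}\]
cover a $3$-cell around $x$ and meet there only in $x$. Both accumulate at $x$, since $m\geq3$. This contradicts the connectedness of a punctured $3$-cell. Hence distinct charts meet only in $x$.

Now shrink the charts so that all the sets $I(y;t,t')$ lie in $V''$. This gives (a). By \eqref{order}, part (c) can fail only if a point $z$ of a box of the $i$-th chart belongs to the original $j$-th chart, with $j\neq i$. Then $x\in\Sigma$ and $[z,x]\in D_i\cap D_j=\{x\}$. So $z\in T_j\subset U_j\cup\{x\}$. But $z\in C_x\cap U^+(t)$ with $t\geq x$, so $z\in U_i$. This is a contradiction.
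\end{proof}

Let $\Lambda^*$ be obtained from $\Lambda$ by replacing each point of $\Lambda\cap\Sigma$ with one copy for each chart at that point. It is a compact metrizable space in which the charts are open. By Lemma \ref{chart}(b), $f$ lifts to a homeomorphism of $\Lambda^*$.

The discs $[D,s]$, $s\in T^*$, are called {\it plaques}. Near any of its points $w$, a plaque consists of the points of $\Lambda^*$ lying over $W^u(w)$. So the plaques define an $f$-invariant {\it leaf topology} on $\Lambda^*$. Its components are surfaces, which we call {\it leaves}.

\begin{lem}\label{leaf}
Every leaf of $\Lambda^*$ is a plane.
\end{lem}

\begin{proof}
A continuum $K$ in a leaf is covered by finitely many plaques. So the diameter of the image of $f^{-n}K$ in $M$ tends to $0$. The same is true in $\Lambda^*$, because $K$ is connected and $\Lambda^*\to\Lambda$ is finite-to-one. For large $n$, the set $f^{-n}K$ thus lies in a chart, and hence in one plaque. So $K$ lies in an open disc of its leaf. The leaf is therefore simply connected and non-compact.
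\end{proof}

Call $[y,s]\in\Lambda^*$ a {\it boundary point} if $s$ is not two-sided. All points over $\Sigma$ are boundary points. By \eqref{order}, any other point is a boundary point exactly when $\Lambda$ accumulates at it from only one of its two sides. So the notion is independent of the chart and invariant under $f$. The boundary points form a union of leaves.

\section{Proof of Theorem \ref{main} and Corollary \ref{per}}

Both results follow from the next proposition.

\begin{prop}\label{dich}
Let $M$ be orientable. Then $M$ contains an open set homeomorphic to the complement of a finite set in $\mathbb T^3$. Moreover, either $f$ is conjugate to a hyperbolic automorphism of $\mathbb T^3$, or $f$ has both a periodic point and a wandering point.
\end{prop}

\begin{proof}
The statement is unchanged when $f$ is replaced by $f^{-1}$. So by Lemma \ref{nonempty} we may assume that $\Lambda\neq\emptyset$.

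\medskip
\noindent{\bf Step 1. Collapsing the gaps.} Write $z\sim z'$ if $z$ and $z'$ lie in a compact connected set $L$ such that $L\cap\Lambda$ is finite and $\diam f^nL\to0$ as $n\to+\infty$. This is an $f$-invariant equivalence relation on $M$.

We claim that a class meeting a box $H$ is a fibre of $\varphi:H\to D\times J$. By Lemma \ref{chart}(c), each fibre is a set $L$ as above. Conversely, let such a set $L$ meet $\varphi^{-1}(y,a)$. Any two sufficiently close points of $L$ lie in each other's local stable sets. So the first coordinate of $\varphi$ is locally constant on $L\cap H$. There are arbitrarily small closed arcs $J'$ around $a$ whose ends $s,s'$ are two-sided and satisfy $[y,s],[y,s']\notin L$. For these arcs, $L\cap\varphi^{-1}(\{y\}\times J')$ is both compact and open in $L$, so it equals $L$. Hence $L\subset\varphi^{-1}(y,a)$, which proves the claim.

Let $\mathcal W$ be the union of the sets $f^{-n}H$ over all boxes $H$ and all $n\geq0$. It is a nonempty open union of classes. Let
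\[q:\mathcal W\longrightarrow Y=\mathcal W/\!\sim\]
be the quotient map. Each set $q(f^{-n}H)$ is open and homeomorphic to $D\times J$, and $q$ is cell-like over it. The classes in $\mathcal W$ are compact and have arbitrarily small saturated neighborhoods, so $Y$ is Hausdorff. Thus $Y$ is a $3$-manifold. Each fibre lies in a cell $f^{-n}Q_x$, and Theorem \ref{ce}(ii) shows that $Y$ is homeomorphic to $\mathcal W$. In particular, $Y$ is orientable.

Each class in $\mathcal W$ meets $\Lambda$ in one non-boundary point or in two boundary points. Let $\tau$ exchange the two points in the second case. In a box, $\tau$ has the form $[y,s]\mapsto[y,s']$, so it is continuous for the leaf topology. Since $q|_{\Lambda\cap\mathcal W}$ is a proper surjection, $Y=(\Lambda\cap\mathcal W)/\tau$.

\medskip
\noindent{\bf Step 2. The set $F=\Lambda\setminus\mathcal W$ is finite.} Consider a chart at $x\in\Lambda$. Every $s\in T^*\setminus\{x\}$ close to $x$ lies strictly between the members of an admissible pair, which we may take to consist of $x$ and a two-sided point. So near $x$ the set $F$ is contained in $W^u(x)$. Hence finitely many local unstable sets cover $F$. Since $f(F)\subset F$, Lemma \ref{finite} shows that $F$ is finite. Boxes contain no point of the invariant set $\Sigma$, so $\Lambda\cap\Sigma\subset F$.

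\medskip
\noindent{\bf Step 3. Filling in the ends of $Y$.} Let $F^*$ be the preimage of $F$ in $\Lambda^*$, and let $p\in F^*$, with chart $[D,T^*]$. As $p$ lies in no box, it is a boundary point. Shrink the chart, and reverse the order if necessary, so that $p$ is the least element of $T^*$ and the only point of $F^*$ in the chart. Then $\tau$ is defined on $D\setminus\{p\}$.

As $y\to p$ in $D$, the point $q(\tau y)=q(y)$ leaves every compact subset of $Y$, because $q$ is proper. So $\tau y$ accumulates only on the finite set $F^*$. Punctured discs are connected, so $\tau y$ converges to a single point $p'\in F^*$. The image under $\tau$ of a small punctured disc around $p$ lies in the chart of $p'$ and is connected in the leaf topology. It therefore lies in one plaque, which must be the plaque of $p'$. Put $\tau p=p'$. In this way $\tau$ becomes an involution of the union of the boundary leaves, continuous for the leaf topology.

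For an open set $D_0\subset D$ and a two-sided $s\in T^*$, consider the open subset
\[N(D_0,s)=\{[y,t]:y\in D_0,\ t\in T^*,\ t<s\}\]
of $\Lambda^*$. Its part outside $D_0$ lies in a box and is saturated for $\tau$. The identifications made in that part turn $N(D_0,s)$ into $D_0\times[0,1)$.

Suppose that $p'=p$. Take for $D_0$ a connected $\tau$-invariant neighborhood of $p$. As $p$ is an isolated fixed point, $\tau$ preserves the orientation of $D_0$. The open subset $q(N(D_0\setminus\{p\},s))$ of $Y$ is then the quotient of the connected manifold $(D_0\setminus\{p\})\times(-1,1)$ by the free, orientation-reversing involution
\[(y,a)\longmapsto(\tau y,-a).\]
This contradicts the orientability of $Y$. Hence $p'\neq p$.

Let $\widehat Y=\Lambda^*/\tau$. A neighborhood of the class $\{p,p'\}$ consists of $D_0\times[0,1)$ and $\tau D_0\times[0,1)$, glued by $\tau$. It is thus a product $D_0\times(-1,1)$. Every class has arbitrarily small saturated neighborhoods. So $\widehat Y$ is a closed $3$-manifold, and $Y$ is the complement of a finite set in it. In particular, $\widehat Y$ is orientable.

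In each of our product neighborhoods in $\widehat Y$, the horizontal slices are the images of open subsets of leaves of $\Lambda^*$. Since $\tau$ preserves the leaf topology, these slices define a $C^0$ foliation of $\widehat Y$. By Lemma \ref{leaf}, the free involution $\tau$ preserves no leaf. It therefore identifies the boundary leaves in pairs, and every leaf of $\widehat Y$ is a plane. By Theorem \ref{planes}, each component of $\widehat Y$ is a $3$-torus. As $\mathcal W$ is homeomorphic to $Y$, the first assertion follows.

\medskip
\noindent{\bf Step 4. The dynamics.} Suppose that $F\neq\emptyset$. Its points are periodic. By Step 3 there is a nontrivial class, so some box $H$ contains a point $z\notin\Lambda$. By (P2), $f^nH$ lies within $\lambda^nc$ of $\Lambda$ for all $n\geq0$. Hence $z$ is wandering.

Suppose that $F=\emptyset$. Then $Y=q(\Lambda)$ is compact, and so is the open set $\mathcal W$. Thus $M=\mathcal W$ is a $3$-torus. Finitely many sets $f^{-n}H$ cover $M$, say with $n\leq n_0$. So every class $L$ satisfies $\diam f^{n_0+j}L\leq2c\lambda^j$ for all $j\geq0$. Since $f$ permutes the classes, they are all points, and $\Lambda=M$. Finitely many open charts cover $M$, so $[y,z]$ exists for all sufficiently close $y$ and $z$. Theorem \ref{torus} completes the proof.
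\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(1) Enclose the finite set of Proposition \ref{dich} in the interior of a tame closed ball of $\mathbb T^3$. The complement of this interior embeds in $M$ with a bicollared boundary sphere. Hence $M$ is homeomorphic to $\mathbb T^3\#M'$.

(2) For orientable $M$ this is contained in Proposition \ref{dich}. Suppose that $M$ is not orientable. Then $f$ lifts to an expansive homeomorphism $\tilde f$ of the orientation double cover, commuting with the deck involution $\iota$. The positively recurrent points of $f$ are dense, and their lifts are positively recurrent. So $\tilde f$ has no wandering points, and we may assume that it is a hyperbolic automorphism $A$ of $\mathbb T^3$.

The characteristic polynomial of $A$ is a cubic without rational roots, so it is irreducible over $\mathbb Q$. The eigenspaces of $\iota_*$ on $H_1(\mathbb T^3;\mathbb Q)$ are $A$-invariant, and therefore $\iota_*=\pm\mathrm{Id}$. As $\iota$ reverses orientation, $\iota_*=-\mathrm{Id}$. Its Lefschetz number is then $8$, although it has no fixed point. This contradiction shows that $M$ is orientable.
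\end{proof}

\begin{proof}[Proof of Corollary \ref{per}]
Passing to a power of $f$, to a component of $M$, and to the orientation cover if necessary, we may assume that $M$ is connected and orientable. Both alternatives of Proposition \ref{dich} provide a periodic point.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} P. Alexandroff, {\it Dimensionstheorie}, Math. Ann. 106 (1932), 161--238.

\bibitem{Arm} S. Armentrout, {\it Cellular decompositions of $3$-manifolds that yield $3$-manifolds}, Mem. Amer. Math. Soc. 107 (1971).

\bibitem{Art} A. Artigue, {\it An expansive homeomorphism of a $3$-manifold with a local stable set that is not locally connected}, arXiv:1801.08803.

\bibitem{ABP} A. Artigue, J. Brum and R. Potrie, {\it Local product structure for expansive homeomorphisms}, Topology Appl. 156 (2009), 674--685.

\bibitem{BD} G. Bell and A. Dranishnikov, {\it On asymptotic dimension of groups}, Algebr. Geom. Topol. 1 (2001), 57--71.

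\bibitem{Ca} D. Calegari, {\it Leafwise smoothing laminations}, Algebr. Geom. Topol. 1 (2001), 579--585.

\bibitem{CK} A. Constantin and B. Kolev, {\it The theorem of Ker\'ekj\'art\'o on periodic homeomorphisms of the disc and the sphere}, Enseign. Math. 40 (1994), 193--204.

\bibitem{Da} R. Daverman, {\it Decompositions of Manifolds}, Academic Press, 1986.

\bibitem{En} R. Engelking, {\it Theory of Dimensions, Finite and Infinite}, Heldermann, 1995.

\bibitem{Fa} A. Fathi, {\it Expansiveness, hyperbolicity and Hausdorff dimension}, Comm. Math. Phys. 126 (1989), 249--262.

\bibitem{FRH} T. Fisher and M. Rodriguez Hertz, {\it Quasi-Anosov diffeomorphisms of $3$-manifolds}, Trans. Amer. Math. Soc. 361 (2009), 3707--3720.

\bibitem{FP} F. Frankl and L. Pontrjagin, {\it Ein Knotensatz mit Anwendung auf die Dimensionstheorie}, Math. Ann. 102 (1930), 785--789.

\bibitem{FR} J. Franks and C. Robinson, {\it A quasi-Anosov diffeomorphism that is not Anosov}, Trans. Amer. Math. Soc. 223 (1976), 267--278.

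\bibitem{Ga} D. Gabai, {\it Foliations and $3$-manifolds}, Proc. Internat. Congress Math. (Kyoto, 1990), 609--619.

\bibitem{Hi2} K. Hiraide, {\it Expansive homeomorphisms with the pseudo-orbit tracing property of $n$-tori}, J. Math. Soc. Japan 41 (1989), 357--389.

\bibitem{Hi} K. Hiraide, {\it Expansive homeomorphisms of compact surfaces are pseudo-Anosov}, Osaka J. Math. 27 (1990), 117--162.

\bibitem{Le} J. Lewowicz, {\it Expansive homeomorphisms of surfaces}, Bol. Soc. Brasil. Mat. 20 (1989), 113--133.

\bibitem{Li} T. Li, {\it Commutator subgroups and foliations without holonomy}, Proc. Amer. Math. Soc. 130 (2002), 2471--2477.

\bibitem{Mane} R. Ma\~n\'e, {\it Expansive homeomorphisms and topological dimension}, Trans. Amer. Math. Soc. 252 (1979), 313--319.

\bibitem{Na} S. Nadler, {\it Continuum Theory: An Introduction}, Marcel Dekker, 1992.

\bibitem{OR} T. O'Brien and W. Reddy, {\it Each compact orientable surface of positive genus admits an expansive homeomorphism}, Pacific J. Math. 35 (1970), 737--741.

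\bibitem{Om} J. Ombach, {\it Equivalent conditions for hyperbolic coordinates}, Topology Appl. 23 (1986), 87--90.

\bibitem{Pe} E. Pearl (ed.), {\it Problems from Topology Proceedings}, arXiv:math/0312456.

\bibitem{Pl} R. Plykin, {\it Hyperbolic attractors of diffeomorphisms}, Russian Math. Surveys 35 (1980), no. 3, 109--121.

\bibitem{Po} R. Potrie, {\it On the work of Jorge Lewowicz on expansive systems}, arXiv:1208.4394.

\bibitem{Ro} H. Rosenberg, {\it Foliations by planes}, Topology 7 (1968), 131--138.

\bibitem{SXY} E. Shi, H. Xu and Z. Yu, {\it The structure of pointwise recurrent expansive homeomorphisms}, arXiv preprint, 2022.

\bibitem{Si} L. Siebenmann, {\it Approximating cellular maps by homeomorphisms}, Topology 11 (1972), 271--294.

\bibitem{V1} J. Vieitez, {\it Expansive homeomorphisms and hyperbolic diffeomorphisms on $3$-manifolds}, Ergodic Theory Dynam. Systems 16 (1996), 591--622.

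\bibitem{V2} J. Vieitez, {\it Lyapunov functions and expansive diffeomorphisms on 3D-manifolds}, Ergodic Theory Dynam. Systems 22 (2002), 601--632.

\bibitem{Wi} R. Wilder, {\it Topology of Manifolds}, Amer. Math. Soc. Colloq. Publ. 32, 1949.

\end{thebibliography}

\end{document}
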